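# Asymptotic expansions and local limit theorems for exponential random graphs in every stable homogeneous phase

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liu, Liu and Lu proved an $O(1/n)$ normal approximation for subgraph counts in dense exponential random graphs at high temperature. We prove this rate at every nondegenerate constant local maximizer of the graphon variational problem, for interactions of any sign and size. We also go beyond the rate. We obtain Edgeworth expansions, the exact Berry–Esseen constants, and a local limit theorem to all orders for every connected subgraph. We identify the second-order fluctuations, which proves a conditional central limit theorem conjectured by Fang, Liu, Su and Wang. Finally, we expand the free energy to all orders, which disproves the mixture conjecture of Bianchi, Collet and Magnanini.

## 1. Introduction

Fix simple graphs $H_1=K_2,H_2,\dots,H_\ell$ without isolated vertices, where $H_2,\dots,H_\ell$ have at least two edges. Write $v(H)$ and $|H|$ for the numbers of vertices and edges of $H$. For a graph $y=(y_e)$ on $[n]$, let $N_H(y)$ be the number of copies of $H$, and set
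$$X_H=n^{2-v(H)}\operatorname{aut}(H)N_H,\qquad T=T_\beta=\sum_j\beta_jX_{H_j}.$$
The exponential random graph model (ERGM) gives $y$ probability proportional to $e^{T(y)}$. It is *ferromagnetic* if $\beta_j\ge0$ for all $j\ge2$. By [CV, CD], it concentrates in cut distance on the graphons maximizing
$$\mathcal F(w)=\sum_j\beta_j\,t(H_j,w)-\tfrac12\iint I(w),\qquad I(u)=u\log u+(1-u)\log(1-u).$$
On constants, $\mathcal F$ equals $f(u)=\sum_j\beta_ju^{|H_j|}-\frac12I(u)$.

### 1.1 Previous results

**Normal approximation.** Liu, Liu and Lu [LLL], improving [FLSZ], proved $O(1/n)$ Kolmogorov and Wasserstein bounds for every subgraph count. They also bounded the difference between a normalized subgraph count and the normalized edge count, in $L^2$ and against Lipschitz functions of the edge count. They did not identify its limit law. Their results cover:

- the ferromagnetic subcritical region, where $f$ has a single critical point and it is nondegenerate;
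- small signed perturbations of that region;
- the Dobrushin region $\sum_j|\beta_j||H_j|(|H_j|-1)<2$.

For noncritical ferromagnetic models at low temperature, Winstein [W] obtained the rate $n^{-1/2+\varepsilon}$. Mukherjee and Winstein [MW] proved central limit theorems inside coexisting phases. Critical ferromagnetic points are treated in [LSSX, MZ]. Miao and Zhao [MZ] also remark that the rate $1/n$ holds for the edge count at a unique nondegenerate ferromagnetic maximizer. For the two-star and edge–triangle models, see [MX, BCM].

**Local and conditional limits.** In the subcritical region, Fang, Liu, Su and Wang [FLSW] proved a local limit theorem for the edge count, with error $n^{-1/8}$ after scaling. They also proved a central limit theorem for two-stars given the edge count, and conjectured one for general subgraphs. For $G(n,p)$, Sah and Sawhney [SS] proved the local limit theorem for all connected subgraphs.

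### 1.2 Stable phases

Fix $p\in(0,1)$ and put $s=p(1-p)$. The free energy of a single vertex of relative degree $u$, in a background of density $p$, is
$$g(u)=\sum_j\beta_j\sum_{x\in V(H_j)}u^{\deg x}p^{|H_j|-\deg x}-I(u).$$
For a graph $H$, define
$$a_H=\#\{\text{pairs of adjacent edges}\}\,p^{|H|-2},\qquad b_H=\#\{\text{pairs of disjoint edges}\}\,p^{|H|-2},$$
$$\tau_H=\#\{\text{triangles}\}\,p^{|H|-3}.$$
Put $a=\sum_j\beta_ja_{H_j}$, and define $b$ and $\tau$ in the same way. Let
$$\rho=-2sf''(p)=1-4s(a+b),\qquad \lambda=-sg''(p)=1-2sa .$$

**Definition.** The pair $(\beta,p)$ is *stable* if $f'(p)=0$, $\rho>0$, $\lambda>0$, and $g(u)<g(p)$ for all $u\in[0,1]\setminus\{p\}$.

Every constant local maximizer of $\mathcal F$ satisfies these conditions with weak inequalities. For $f$ this is clear. For $g$, changing the value $p$ to $u$ on all pairs meeting a set of measure $\epsilon$ changes $\mathcal F$ by $\epsilon(g(u)-g(p))+O(\epsilon^2)$. So stability asks only for nondegeneracy.

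Let $\mathcal R$ be the set of $\beta$ for which $\mathcal F$ has a unique maximizer, and this maximizer is a constant $p$ with $(\beta,p)$ stable.

**Proposition 1.**

1. $\mathcal R$ is open and contains the Dobrushin region.
2. In a ferromagnetic model, every global maximizer $p$ of $f$ with $f''(p)<0$ is stable. If it is the only global maximizer, then $\beta\in\mathcal R$.
3. If $\beta_j\le0$ for all $j\ge2$, then $\beta\in\mathcal R$ whenever all maximizers of $\mathcal F$ are constant. This holds for all such $\beta$ if the $H_j$ are Sidorenko graphs, such as trees, even cycles or complete bipartite graphs.

### 1.3 Results

Throughout, $(\beta,p)$ ranges over a fixed compact set of stable pairs, $n$ is large, and all bounds are uniform. Fix a sufficiently small $\eta>0$. Let $\mathbb P$ be the ERGM conditioned on the *well*
$$\Omega=\{y:\|y-p\|_\square\le\eta\},$$
and let $Y\sim\mathbb P$. On compact subsets of $\mathcal R$, the well has probability $1-O(e^{-cn^2})$. **There, all three theorems hold for the unconditioned model.** Elsewhere they describe coexisting and metastable phases.

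Let $H$ be any nonempty graph without isolated vertices. (Isolated vertices only multiply $N_H$ by a deterministic factor.) Since coefficients may vanish, we assume $H$ is one of the $H_j$. Let $k_H$ be the largest number of vertices in a component of $H$, and put
$$\sigma_H^2=\operatorname{Var}N_H,\qquad W_H=(N_H-\mathbb EN_H)/\sigma_H.$$
Let $\phi$ be the standard normal density. We write $d_K$ and $d_W$ for the Kolmogorov and Wasserstein distances to a possibly signed density.

**Theorem A.** The mean and variance of $X_H$ have asymptotic expansions in powers of $1/n$, and
$$\operatorname{Var}X_H=2|H|^2p^{2|H|-2}\frac s\rho\,n^2+O(n).$$
There are polynomials $Q_j$, independent of $n$, such that $\phi_M=\phi\cdot\big(1+\sum_{j=1}^{M-1}n^{-j}Q_j\big)$ has the following properties.

**(a)** We have $d_K(W_H,\phi_{k_H-1})+d_W(W_H,\phi_{k_H-1})=O(n^{1-k_H})$. In particular,
$$d_K(W_H,\phi)+d_W(W_H,\phi)=O(1/n).$$

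**(b)** We have $Q_1(x)=\frac{\gamma_H}6(x^3-3x)$, where
$$\gamma_H=\sqrt{\frac{2s}{\rho}}\Big(\frac{2s}\rho f'''(p)+\frac{3(|H|-1)}p\Big).$$
If $H$ is not a matching, then
$$d_K(W_H,\phi)=\frac{|\gamma_H|\phi(0)}{6n}+O(n^{-2}),\qquad d_W(W_H,\phi)=\frac{2|\gamma_H|\phi(1)}{3n}+O(n^{-2}).$$

**(c)** If $H$ is connected, then for every $M$,
$$\sup_{m\in\mathbb Z}\Big|\sigma_H\,\mathbb P(N_H=m)-\phi_M\Big(\frac{m-\mathbb EN_H}{\sigma_H}\Big)\Big|=O(n^{-M}).$$

Connectedness cannot be dropped from (c), even for $G(n,p)$ [SS].

Next we subtract the contribution of the edge count. Put
$$\widetilde X_H=X_H-|H|p^{|H|-1}X_{K_2},\qquad D_H=\widetilde X_H-\mathbb E\widetilde X_H,\qquad W=W_{K_2}.$$
The difference studied in [LLL] is $D_H$ divided by a scale of order $n$.

**Theorem B.** We have
$$\mathbb E\widetilde X_H=n^2(1-|H|)p^{|H|}+n\Big[\Big(|H|-\tbinom{v(H)}2\Big)p^{|H|}+sa_H\big(\lambda^{-1}-1\big)+6s^3\tau\tau_H\Big]+O(1).\tag{1}$$

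**(a)** $|\mathbb E[D_H\psi(W)]|\le C$ for every function $\psi$ with $|\psi(x)|\le1+|x|$. No regularity of $\psi$ is needed.

**(b)** Let the parameters be fixed or convergent, and let $m=\mathbb EN_{K_2}+O(n)$ be an integer. Conditionally on $N_{K_2}=m$, the vector $(D_{H_j}/\sqrt n)_j$ converges in law to a centered Gaussian vector with covariance
$$\Sigma_{HH'}=2s^2\lambda^{-2}a_Ha_{H'}+6s^3\tau_H\tau_{H'}.$$
Without conditioning on $N_{K_2}$, it has the same limit and is asymptotically independent of $W$. Moreover, $\mathbb ED_H^2=(\Sigma_{HH}+o(1))n$.

Part (b), with (1), is the conditional central limit theorem conjectured in [FLSW, Conjecture 1.1], now in every stable phase.

**Theorem C.** There are coefficients $F_j(\beta,p)$ such that, for every $M$,
$$\log\sum_{y\in\Omega}e^{T(y)}=\sum_{j=0}^{M+1}n^{2-j}F_j+O(n^{-M}).$$
Here $F_0=f(p)$ and
$$F_1=-f(p)-\sum_j\beta_j\Big(\tbinom{v(H_j)}2-1\Big)p^{|H_j|}-\tfrac12(\log\lambda+1-\lambda)+3s^3\tau^2 .$$

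The function $F_1+f$ appears in [MZ] as a finite-size correction at critical points. Theorem C determines the weights of coexisting stable phases.

**Corollary D.** In the edge–triangle model ($\ell=2$, $H_2=K_3$, $\beta_2>0$), suppose $f$ has two global maximizers $p_1<p_2$. Then the unconditioned graph lies in the well of $p_1$ with probability
$$1-O\big(\exp\{-\tfrac38\beta_2(p_2^3-p_1^3)n\}\big).$$

Thus Theorems A and B hold without conditioning on the whole first-order transition curve. The conjecture in [BCM, §3], that both phases have positive limiting weight there, is false.

We do not treat degenerate or nonconstant maximizers.

**Method and credit.** The proof uses neither monotonicity nor mixing estimates. Section 3 concentrates the local fields, using Chatterjee's approach to mean-field equations [C]. Section 4 solves a hierarchy of moment equations, in the spirit of loop equations for random matrices [BG]. This gives a differential equation for the characteristic function, as in Tikhomirov's method [T]. Section 5 treats high frequencies. It extracts a product measure from the ERGM and then applies a variant of the decoupling method of [B, SS].

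## 2. Stable phases

Let $\Delta_eF=F|_{y_e=1}-F|_{y_e=0}$ and $\Delta_S=\prod_{e\in S}\Delta_e$. If the set of pairs $S$ covers $v(S)$ vertices, counting embeddings gives
$$0\le\Delta_SN_H\le Cn^{v(H)-v(S)},\qquad|\Delta_ST|\le Cn^{2-v(S)}.\tag{2}$$
Let $\Psi(x)=e^x/(1+e^x)$, with inverse $\operatorname{logit}=I'$. The equation $f'(p)=0$ reads $\operatorname{logit}p=2\sum_j\beta_j|H_j|p^{|H_j|-1}$. Equivalently,
$$T=\tfrac12\operatorname{logit}(p)\,X_{K_2}+\sum_{j\ge2}\beta_j\widetilde X_{H_j}.\tag{3}$$
We may therefore use $(p,\beta_2,\dots,\beta_\ell)$ as coordinates for stable pairs.

Since $g'(p)=2f'(p)=0$, the ratio $(g(p)-g(u))/(u-p)^2$ extends continuously to $u=p$. The last two stability conditions say that it is positive on $[0,1]$. So the stable set is open. For fixed $p$ it is convex and contains the point $\beta_2=\dots=\beta_\ell=0$. We enlarge our compact set to contain a neighborhood of the original one and the segments to these points.

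Put
$$J(d)=I(p+d)-I(p)-I'(p)d,\qquad P(d)=g(p+d)-g(p)+J(d).$$
Then $2d^2\le J(d)\le Cd^2$, and $P$ is a polynomial with $P(d)=ad^2+O(d^3)$. Stability gives a constant $0<\kappa<\min(1,\lambda,\rho)$ with
$$P\le(1-\kappa)J\quad\text{on }[-p,1-p].\tag{4}$$

**Lemma 2.** If $\eta$ is small, then $\mathcal F(w)\le\mathcal F(p)-\frac\kappa2\|w-p\|_2^2$ whenever $\|w-p\|_\square\le2\eta$.

*Proof.* Put $U=w-p$, $\epsilon=\|U\|_2$, $d(x)=\int U(x,x')\,dx'$ and $\bar d=\int d$. The counting lemma gives $\mathcal F(w)-\mathcal F(p)\le C\eta-\epsilon^2$. So it suffices to treat $\epsilon$ below a small constant independent of $\eta$.

Expand $t(H_j,p+U)$ over subsets of edges. A subset with at least three edges that is not a star contains three edges forming a graph of maximum degree at most two. By the generalized Hölder inequality [F], it contributes $O(\epsilon^3)$. The linear terms cancel because $f'(p)=0$. Hence
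$$\mathcal F(w)-\mathcal F(p)=\int P(d)+b\bar d^{\,2}-\tfrac12\iint J(U)+O(\epsilon^3).$$

Let $A=\{|d|>\epsilon^{1/4}\}$, so that $|A|\le\epsilon^{3/2}$. Let $U_0=U1_{A^c\times A^c}$, with degree function $d_0$ of mean $\bar d_0$ and variance $V$. On $A^c$ we have $|d-d_0|\le|A|$. By (4) and Jensen's inequality, respectively,
$$\int P(d)+b\bar d^{\,2}\le(1-\kappa)\int_AJ(d)+aV+(a+b)\bar d_0^{\,2}+O(\epsilon^{9/4}),$$
$$\tfrac12\iint J(U)\ge\int_AJ(d)+\tfrac12\iint J(U_0)-O(\epsilon^3).$$
Legendre duality gives $J(u)\ge\theta u-s\theta^2/2-C|\theta|^3$. Taking $\theta=(d_0(x)+d_0(x')-\bar d_0)/s$ yields
$$\iint J(U_0)\ge\frac{\bar d_0^{\,2}+2V}{2s}-O(\epsilon^{9/4}).$$
Apply these lower bounds to a fraction $1-\kappa$ of the entropy term, and apply $J(u)\ge2u^2$ to the rest. This gives
$$\mathcal F(w)-\mathcal F(p)\le-\kappa\epsilon^2+\frac{\kappa-\lambda}{2s}V+\frac{\kappa-\rho}{4s}\bar d_0^{\,2}+O(\epsilon^{9/4})\le-\frac\kappa2\epsilon^2.\qquad\square$$

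By the large deviation principle [CV] and Varadhan's lemma, $n^{-2}\log\sum_{y\in\mathcal C}e^{T(y)}$ is asymptotically at most $\sup_{\mathcal C}\mathcal F$ for closed sets $\mathcal C$ of graphons. For open sets it is asymptotically at least this supremum. So Lemma 2 gives, for each $\delta>0$,
$$\mathbb P(\|Y-p\|_\square>\delta)\le C_\delta e^{-c_\delta n^2}.\tag{5}$$
Uniformity follows by compactness, since $T_\beta/n^2$ is uniformly Lipschitz in $\beta$.

We will often condition on all but $o(n^2)$ pairs. By (5), with probability $1-O(e^{-cn^2})$ every completion then lies in $\Omega$, so the conditional law is proportional to $e^T$ with no constraint. We omit these exponentially small errors below.

*Proof of Proposition 1.* Let $\beta\in\mathcal R$. Nearby parameters have a stable point near $p$, by the implicit function theorem. By Lemma 2, this point is the unique maximizer in a fixed cut ball around $p$. Outside the ball, compactness and upper semicontinuity give $\sup\mathcal F<\mathcal F(p)$, and this gap persists under perturbation. So $\mathcal R$ is open, and the well has probability $1-O(e^{-cn^2})$ locally uniformly.

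In the Dobrushin region and in ferromagnetic models, all maximizers of $\mathcal F$ are constant [CD, Theorems 4.1, 4.2 and 6.2]. In the Dobrushin region we have $f'',g''<0$ on $(0,1)$, because $I''\ge4$ and $\sum_x\deg x(\deg x-1)\le|H|(|H|-1)$. This proves part 1.

In a ferromagnetic model, $\lambda\ge\rho$. Also, weighted AM–GM gives
$$\sum_xu^{\deg x}p^{|H|-\deg x}\le2u^{|H|}+(v(H)-2)p^{|H|},$$
with equality for $H=K_2$, and strictly if $|H|\ge2$ and $u\ne p$. Hence $g(u)-g(p)\le2(f(u)-f(p))\le0$. For $u\ne p$, the first inequality is strict if some $\beta_j$ with $j\ge2$ is positive, and the second is strict otherwise. This proves part 2.

If $\beta_j\le0$ for all $j\ge2$, then again $f'',g''<0$. Sidorenko's inequality $t(H_j,w)\ge(\iint w)^{|H_j|}$ and Jensen's inequality give $\mathcal F(w)\le f(\iint w)$, strictly unless $w$ is constant. This proves part 3. $\square$

## 3. Concentration of the local fields

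Put
$$\xi_e=Y_e-p,\qquad \zeta_e=\Delta_eT-\operatorname{logit}p,\qquad q_e=\Psi(\Delta_eT),\qquad\omega_e=q_e-p.$$
A *rooted graph* $K$ has an independent set of roots, placed at fixed distinct vertices of $[n]$. For an array $h=(h_e)$, let $t_K(h)$ be the average of $\prod_{e\in K}h_{\iota(e)}$ over injections $\iota$ extending this placement. Let $\bar h_x$ be the average of $h$ over pairs containing $x$, and let $\bar h$ be its average over all pairs.

Substituting $Y=p+\xi$ in $\Delta_{12}T$ gives
$$\zeta_{12}=2a(\bar\xi_1+\bar\xi_2)+4b\,\bar\xi+\sum_{|K|\ge2}c_Kt_K(\xi)+O(1/n).\tag{6}$$
The sum is over finitely many graphs rooted at $1,2$, and the $c_K$ are bounded.

**Lemma 3.** For every rooted graph $K$ with at least one edge and every $r\ge1$,
$$\|t_K(\xi)\|_r+\|\zeta_e\|_r\le C_{K,r}\,n^{-1/2}.$$

*Proof.* **Step 1: qualitative smallness.** We show that, for each $\delta>0$,
$$\mathbb P(|t_K(\xi)|>\delta)+\mathbb P(|\zeta_e|>\delta)\le C_\delta e^{-c_\delta n}.\tag{7}$$
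By (6), it suffices to treat $t_K$. If $K$ has an edge between two non-roots, then $|t_K(\xi)|\le4\|Y-p\|_\square+C/n$, and (5) applies.

Otherwise, some non-root is adjacent to a root $x$ and has only roots as neighbors. Average over its image first. It then suffices to bound the probability of
$$\mathcal E=\Big\{\Big|\sum_j\xi_{xj}A_j\Big|>\delta n\Big\},$$
where the weights $A_j\in[-1,1]$ are determined by the graph $Y-x$.

Condition on $Y-x$. By (5), we may assume it is within cut distance $\delta'$ of $p$. Let $p+d$ be the density of the row $(Y_{xj})_j$, and let $\mathbb P_p$ be the i.i.d. Bernoulli$(p)$ law on rows. By the counting lemma with vertex weights, the embeddings through $x$ contribute $n(g+I)(p+d)+O(\delta'n)$ to $T$. So the row has $\mathbb P_p$-density proportional to
$$\exp\{(n-1)P(d)+O(\delta'n)\}.$$
By Jensen's inequality, the normalizing constant is at least $e^{-C\delta'n}$. Each of the $n$ values of $d$ has $\mathbb P_p$-probability at most $e^{-(n-1)J(d)}$. By (4) and the inequalities of Hölder and Hoeffding, the conditional probability of $\mathcal E$ is at most
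$$e^{C\delta'n}\big(\mathbb E_pe^{(n-1)J(d)}\big)^{1-\kappa}\,\mathbb P_p(\mathcal E)^\kappa\le 2n\,e^{C\delta'n-\kappa\delta^2n/2}.$$
Taking $\delta'$ small proves (7).

**Step 2: replacing $\xi$ by $\omega$.** We show that
$$\|t_K(\xi)-t_K(\omega)\|_r\le C_rn^{-1/2}.\tag{8}$$
Replace the factors one at a time. For the edge being replaced, fix the images of all vertices of $K$ except one non-root endpoint. It suffices to bound
$$F=\frac1{n'}\sum_j(Y_{xj}-q_{xj})A_j,$$
where $j$ runs over the $n'=n-O(1)$ unused vertices. Here $A_j$ is a product of factors $\xi_e$ and $\omega_e$, and no such $e$ has the form $xj'$ with $j'$ unused.

By (2), $|\Delta_{e'}q_e|\le C/n$ for all $e,e'$. So $\Delta_{xj'}A_j$ and $\Delta_{xj'}F$ are $O(1/n)$. The identity $\mathbb E[(Y_e-q_e)G]=\mathbb E[q_e(1-q_e)\Delta_eG]$ now gives, for integers $r\ge1$,
$$\mathbb EF^{2r}\le\max_j\mathbb E\big|\Delta_{xj}(A_jF^{2r-1})\big|\le\frac{C_r}n\big(\|F\|_{2r}+1/n\big)^{2r-2}.$$
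Hence $\|F\|_{2r}\le C_rn^{-1/2}$, which proves (8).

**Step 3: linear stability.** Let $z=\|\zeta_e\|_r$, which does not depend on $e$. Write $\mathrm{err}$ for any variable with $L^r$ norm at most $C\delta z+C_{r,\delta}n^{-1/2}$, where $C$ does not depend on $\delta$.

We have $|\omega_e|\le|\zeta_e|$ and $\omega_e=s\zeta_e+O(\zeta_e^2)$. By (7), $\zeta_e\zeta_{e'}=\mathrm{err}$. So (6) and (8) give
$$\zeta_{ij}=2a(\bar\omega_i+\bar\omega_j)+4b\,\bar\omega+\mathrm{err},\qquad\omega_{ij}=s\zeta_{ij}+\mathrm{err}.$$
Averaging over all pairs gives $\rho\,\bar\omega=\mathrm{err}$. Averaging over $j$ then gives $\lambda\,\bar\omega_i=\mathrm{err}$. Thus $z\le C\delta z+C_{r,\delta}n^{-1/2}$. Taking $\delta$ small bounds $z$, and (8) then bounds $t_K(\xi)$. $\square$

## 4. The moment hierarchy

Since $\rho\neq0$, the solution $p$ of $f'(p)=0$ extends holomorphically to a fixed complex neighborhood of $\beta$. Take
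$$\beta'\in\beta+\mathrm i\mathbb R^\ell,\qquad|\beta'-\beta|\le n^{-1/2}.$$
In this section, primes denote quantities evaluated at $\beta'$ and the corresponding solution $p'$. Put
$$\langle G\rangle=\mathbb E\big[G\,e^{T_{\beta'}-T_\beta}\big],\qquad\xi'_K=\prod_{e\in K}(Y_e-p'),\qquad m_K=\langle\xi'_K\rangle .$$
By exchangeability, $m_K$ depends only on the isomorphism type of the edge set $K$. Note that $m_\varnothing=\langle1\rangle$ and $|e^{T_{\beta'}-T_\beta}|=1$. Also $\zeta_e'=\zeta_e+O(n^{-1/2})$, so $\|\zeta'_e\|_r\le C_rn^{-1/2}$.

**Proposition 4.** For every nonempty $K$ and every $M$,
$$m_K=\langle1\rangle\sum_{j=1}^{M-1}A_{K,j}(\beta')\,n^{-j}+O(n^{-M}),$$
where the $A_{K,j}$ are real polynomials in $\beta',p',1/\lambda',1/\rho'$. If $|K|\ge2$, then $A_{K,1}(\beta)$ equals $s(\lambda^{-1}-1)$ for the two-edge path, $6s^3\tau$ for the triangle, and $0$ otherwise.

*Proof.* **Step 1: large graphs are negligible.** Let $d_*=\max_j|H_j|$. Condition on the pairs outside $K$, and write
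$$T_{\beta'}=T_{\beta'}|_{y_K=0}+\operatorname{logit}(p')\sum_{e\in K}y_e+R(y_K).$$
The polynomial $R$ has degree at most $d_*$, vanishes at $0$, and satisfies $\Delta_eR=\zeta'_e$. By (2),
$$\|R\|_\infty\le\sum_{e\in K}|\zeta'_e(Y)|+C/n\le C.$$
Since $\sum_{y\in\{0,1\}}(y-p')\big(\frac{p'}{1-p'}\big)^y=0$, a monomial missing some edge of $K$ contributes nothing when $e^R$ is expanded in $\sum_{y_K}\xi'_Ke^{T_{\beta'}}$. So the powers $R^r$ with $rd_*<|K|$ contribute nothing. Dividing by $\sum_{y_K}e^{T_\beta}$ and taking expectations gives
$$|m_K|\le C\,\mathbb E\|R\|_\infty^{\lceil|K|/d_*\rceil}\le C_Kn^{-|K|/(2d_*)}.\tag{9}$$

**Step 2: the equations.** Let $e=xy\in K$. Summing over the value of $Y_e$ and using Taylor's formula,
$$m_K=\big\langle(\Psi(\operatorname{logit}p'+\zeta'_e)-p')\,\xi'_{K-e}\big\rangle=\sum_{r=1}^{2M-1}\frac{\Psi^{(r)}(\operatorname{logit}p')}{r!}\big\langle(\zeta'_e)^r\xi'_{K-e}\big\rangle+O(n^{-M}).$$
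The derivatives of $\Psi$ here are polynomials in $p'$, and the first is $s'$.

The exact form of (6) is
$$\zeta'_e=\sum_\Gamma c_\Gamma\,n^{-u(\Gamma)}\sum_\iota\xi'_{\iota(\Gamma)} .$$
Here $\Gamma$ runs over finitely many graphs rooted at $x,y$, with $u(\Gamma)$ non-root vertices, none of them isolated. Each $c_\Gamma$ is a polynomial in $\beta',p',1/n$. At $1/n=0$ it equals:

- $0$ for the empty graph;
- $2a'$ for a pendant edge at a given root;
- $4b'$ for an edge avoiding the roots;
- $6\tau'$ for the two-edge path from $x$ to $y$.

Multiply out $(\zeta_e')^r\xi'_{K-e}$. Sort the terms by the coincidences of non-root vertices with one another and with vertices of $K$. Consider a pattern in which $u$ non-root vertices in total occupy $u_0$ distinct vertices outside $K$. Its weight is $n^{u_0-u}$ times a polynomial in $1/n$ with constant term $1$. Remove repeated pairs using $(\xi')^2=(1-2p')\xi'+s'$. The result is a finite linear combination of moments $m_G$, with coefficients polynomial in $\beta',p',1/n$.

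Terms of order $n^0$ have no coincidences, and all their graphs $\Gamma$ are nonempty. So they have $|G|\ge|K|$, with equality only when $r=1$ and $|\Gamma|=1$. Let $K_x$, $K_y$ and $K_*$ be obtained from $K-e$ by adding, with new vertices, a pendant edge at $x$, a pendant edge at $y$, and an isolated edge, respectively. Then
$$m_K=2s'a'(m_{K_x}+m_{K_y})+4s'b'\,m_{K_*}+\sum_{|G|>|K|}c_{K,G}\,m_G+\frac1n\sum_G\tilde c_{K,G}(1/n)\,m_G+O(n^{-M}).\tag{10}$$

**Step 3: solving the equations.** By (9), graphs with at least $2d_*M$ edges can be absorbed into the error. For each of the finitely many remaining nonempty graphs $K$, choose $e$ as follows.

1. If $K$ has an isolated edge, take it. Then $K_x\cong K_y\cong K_*\cong K$.
2. Otherwise, if $K$ has a leaf $y$, take its edge $xy$. Then $K_x\cong K$, and $K_y\cong K_*$ is of type 1.
3. Otherwise take any edge. Then $K_x,K_y,K_*$ are of type 1 or 2.

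Order the graphs by decreasing number of edges, and then by type. For the vector $\mathbf m=(m_K)$, system (10) becomes
$$B\mathbf m=\tfrac1n\big(C(1/n)\,\mathbf m+\mathbf c(1/n)\langle1\rangle\big)+O(n^{-M}).$$
The matrix $B$ is triangular, with diagonal entries $\rho'$, $\lambda'$ and $1$ for the three types. A Neumann series gives the expansion. Its coefficients do not depend on $M$, by uniqueness of asymptotic expansions at real parameters and analytic continuation.

**Step 4: the first coefficients.** We have $B(A_{K,1})_K=\mathbf c(0)$. Let $|K|\ge2$.

A term $m_\varnothing/n$ arises only if every pair is repeated. In particular, some non-root vertex must coincide with a vertex $w\notin\{x,y\}$ of $K$. At order $1/n$ there is no further coincidence. So there is no other non-root vertex, since its edges would not be repeated. Hence $r=1$ and $\iota(\Gamma)=K-e\subseteq\{xw,yw\}$. Therefore $\mathbf c_K(0)$ equals $2as^2=s(1-\lambda)$ for the two-edge path, $6\tau s^3$ for the triangle, and $0$ otherwise.

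No term of order $n^0$ on the right of (10) is a triangle, because each contains a new vertex and a nonadjacent vertex of $K$ outside $\{x,y\}$. Solving the triangular system gives the stated values. $\square$

With $v=v(H)$, we have $\langle X_H\rangle=n^{2-v}(n)_v\sum_{K\subseteq E(H)}(p')^{|H|-|K|}m_K$. Thus, for every $M$,
$$\langle X_H\rangle=\langle1\rangle\sum_{j=0}^{M+1}n^{2-j}\mu_{H,j}(\beta')+O(n^{-M}),\qquad\mu_{H,0}(\beta')=(p')^{|H|}.\tag{11}$$
The $\mu_{H,j}$ are holomorphic near $\beta$ and real at real parameters. In $\mathbb E\widetilde X_H$, the terms $A_{K_2,1}$ cancel. Proposition 4 therefore gives (1).

## 5. High frequencies

Let $v=v(H)$, and write $Y_S=\prod_{e\in S}Y_e$.

**Proposition 5.** There is $c_0>0$ such that, for every $M$ and every set $S_0$ of boundedly many pairs,
$$\mathbb E\big[Y_{S_0}e^{\mathrm i\theta N_H}\big]=O(n^{-M})\qquad\text{for }n^{3/2-v}\le|\theta|\le c_0n^{k_H-v}.$$
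If $H$ is connected, this holds for $n^{3/2-v}\le|\theta|\le\pi$.

### 5.1 Inequalities for product measures

Let $\pi=\bigotimes_e\mathrm{Bernoulli}(\pi_e)$ and $\chi_S=\prod_{e\in S}(y_e-\pi_e)$. Every function has the expansion $F=\sum_S\pi(\Delta_SF)\chi_S$.

Martingale differences satisfy $\|\sum_id_i\|_r^2\le(r-1)\sum_i\|d_i\|_r^2$ for $r\ge2$ [R]. Hence
$$\|F-\pi F\|_r^2\le(r-1)\sum_e\|\Delta_eF\|_r^2.$$
Iterating this for a polynomial of bounded degree gives
$$\Big\|\sum_Sc_S\chi_S\Big\|_r^2\le C_r\sum_Sc_S^2.\tag{12}$$
If $F$ has no terms with $|S|\le1$, two applications give $\|F\|_r\le r\delta(F)$, where $\delta(F)^2=\sum_{e,e'}\|\Delta_e\Delta_{e'}F\|_\infty^2$. This yields second-order concentration, as in [BGS]:
$$\pi(|F|>x)\le Ce^{-cx/\delta(F)}.\tag{13}$$

### 5.2 Extracting a product measure

Set $\varepsilon=1/(10v)$ and $L=\lceil n^{2\varepsilon}\rceil$, and let $1\le m\le n^{(2-\varepsilon)/3}$. Take disjoint vertex sets $V_1,\dots,V_L$, each of size at most $vm$. Let the *block* $\mathcal A_l$ be a set of pairs inside $V_l$. Freeze all pairs outside $\mathcal A=\bigcup_l\mathcal A_l$, and let $\nu\propto e^T$ be the resulting law on $\{0,1\}^{\mathcal A}$.

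**Lemma 6.** There is a product measure $\pi$ on $\{0,1\}^{\mathcal A}$, with all $\pi_e\in[c,1-c]$, such that for all $|G|\le1$ and all $M$,
$$|\nu(G)|\le C_Mn^{-M}+n^{C_M}\max_{\mathcal J\subseteq[L],\ |\mathcal J|\ge L/4}\|\pi_{\mathcal J}G\|_\infty .$$
Here $\pi_{\mathcal J}$ averages over the blocks in $\mathcal J$, with the other blocks fixed. The constants do not depend on the frozen pairs.

*Proof.* By Brouwer's theorem, we can choose $\pi$ with $\pi_e=\Psi(\pi(\Delta_eT))$ for all $e\in\mathcal A$. By (2), $\pi_e\in[c,1-c]$. Then $\nu\propto e^R\pi$, where
$$R=\sum_{|S|\ge2}\pi(\Delta_ST)\chi_S=\sum_lR_l+R_*$$
and $R_l$ collects the terms with $S\subseteq\mathcal A_l$.

For $e,e'\in\mathcal A_l$, the function $\Delta_e\Delta_{e'}R_l$ is the average of $\Delta_e\Delta_{e'}T$ over the other blocks. So (2) gives
$$\delta(R_l)^2\le C(m^3n^{-2}+m^4n^{-4})\le Cn^{-\varepsilon}.$$
For the same $e,e'$, the function $\Delta_e\Delta_{e'}R_*$ is bounded by the oscillation of $\Delta_e\Delta_{e'}T$ over the other blocks. Only embeddings that use a vertex of another block contribute, so the bound (2) gains a factor $CLm/n$. For $e,e'$ in different blocks, $\Delta_e\Delta_{e'}R_*=O(n^{-2})$. Since $\varepsilon\le1/20$,
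$$\delta(R_*)^2\le CL(Lm/n)^2+C(Lm^2)^2n^{-4}\le Cn^{-1/3}.$$

Let $w_l=e^{R_l}/\pi(e^{R_l})$ and $\tilde\pi=(\prod_lw_l)\pi$. The blocks are independent under $\tilde\pi$. By (13),
$$\pi(w_l^2)\le4,\qquad\pi(w_l<\tfrac12)\le C\exp(-cn^{\varepsilon/2}).\tag{14}$$
Cauchy–Schwarz and (13) give $\tilde\pi(|R_*|>x)\le C2^L\exp(-cxn^{1/6})$. Since $L\le2n^{1/10}$, the factor $2^L$ is absorbed for $x\ge n^{-1/20}$. Hence
$$\tilde\pi\big(|R_*|^re^{|R_*|}\big)\le C_rn^{-r/20},\qquad\tilde\pi(e^{R_*})\ge\tfrac12 .$$

In $\nu(G)=\tilde\pi(Ge^{R_*})/\tilde\pi(e^{R_*})$, we can therefore replace the exponential in the numerator by its Taylor polynomial of degree $20M$, with error $O(n^{-M})$. That polynomial is a combination of monomials $y_S$ with $|S|\le C_M$, and its coefficients have absolute sum at most $n^{C_M}$. It remains to bound each $\tilde\pi(y_SG)$.

By (14), the law of each block under $\tilde\pi$ is within total variation $C\exp(-cn^{\varepsilon/2})$ of an equal mixture of its $\pi$-law and some other law. Choose the mixture components by independent fair coins. With probability $1-O(e^{-cL})$, at least $L/4$ blocks disjoint from $S$ receive their $\pi$-law. Integrating over these blocks first proves the lemma. $\square$

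### 5.3 Proof of Proposition 5

**Choice of scales.** First let $n^{3/2-v}\le|\theta|\le c_0n^{k_H-v}$. Choose the least $k\ge2$ such that $\vartheta:=|\theta|n^{v-k}\le c_0$. Then $k\le k_H$. We have $\vartheta\ge n^{-1/2}$ if $k=2$, and $\vartheta\ge c_0/n$ if $k\ge3$. Set
$$m=\big\lfloor\min\{n^{(2-\varepsilon)/3},\,(c_0/\vartheta)^{2/k}\}\big\rfloor\ge1 .$$
In both cases, for some $c_1=c_1(c_0)>0$,
$$c_1n^{-\varepsilon}\le\vartheta^2m^k\le c_0^2.\tag{15}$$

**Choice of blocks.** Let $\Gamma$ be a connected induced subgraph of $H$ with $k$ vertices. Choose the sets $V_l$ to avoid the vertices of $S_0$. Let each $V_l$ consist of $k$ classes of size $m$, labelled by $V(\Gamma)$. For each edge $\alpha$ of $\Gamma$, put into $\mathcal A_l$ all pairs between the two corresponding classes, and give them the color $\alpha$.

Call $S\subseteq\mathcal A$ *colorful* if it contains every color. A colorful set covers at least $k$ vertices. If it covers exactly $k$, it is a copy of $\Gamma$ with one vertex of each label. Since $\Gamma$ is connected, it then lies in a single block. Call such sets *transversal*. Each block contains $m^k$ of them.

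Apply Lemma 3 to the subgraphs of $H-E(\Gamma)$ rooted at $V(\Gamma)$, with Markov's inequality and a union bound. With probability $1-O(n^{-M})$, every transversal $S$ has at least $cn^{v-k}$ extensions to $H$ whose other vertices lie outside $\bigcup_lV_l$ and whose other edges are present. This event depends only on pairs outside $\mathcal A$. Freeze those pairs in this event. Then, for all configurations on $\mathcal A$,
$$\Delta_SN_H\ge cn^{v-k}\quad\text{for every transversal }S.\tag{16}$$
By Lemma 6, it suffices to show that $\pi_{\mathcal J}(e^{\mathrm i\theta N_H})=O(n^{-M'})$ for every $M'$, uniformly over $|\mathcal J|\ge L/4$ and the values of the other blocks.

**Decoupling.** Expand $N_H=\sum_Sc_S\chi_S$ in the variables of the blocks in $\mathcal J$, so that $c_S=\pi_{\mathcal J}(\Delta_SN_H)$. Let $y,y'$ be independent samples of these variables, with expectation $\mathbf E$. Applying Cauchy–Schwarz once for each color gives the box inequality
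$$\big|\pi_{\mathcal J}(e^{\mathrm i\theta N_H})\big|^{2^{|\Gamma|}}\le\mathbf Ee^{\mathrm iU},\qquad U=\theta\sum_{S\text{ colorful}}c_S\prod_{\alpha\in E(\Gamma)}\big(\chi_{S_\alpha}(y)-\chi_{S_\alpha}(y')\big),$$
where $S_\alpha$ is the part of $S$ of color $\alpha$. Write $U=\sum_{l\in\mathcal J}U_l+U_*$, where $U_l$ collects the transversal sets in block $l$.

The $U_l$ are independent and centered. By orthogonality and (16), $\mathbf EU_l^2\ge c\vartheta^2m^k$. By (2) and (12), $\mathbf E|U_l|^3\le C(\vartheta^2m^k)^{3/2}$. If $c_0$ is small, Taylor's formula and (15) give
$$|\mathbf Ee^{\mathrm iU_l}|\le1-c\vartheta^2m^k\le\exp(-cc_1n^{-\varepsilon}).$$
The sets in $U_*$ cover between $k+1$ and $v$ vertices. So (2), (12) and (15) give
$$\|U_*\|_r^2\le C_r\vartheta^2\sum_{j=1}^{v-k}n^{-2j}(Lm)^{k+j}\le C_rL^{k+1}mn^{-2}\le C_r/n.$$
Replace $e^{\mathrm iU_*}$ by its Taylor polynomial of degree $r-1$, at a cost $O(n^{-r/2})$. The coefficients of this polynomial have absolute sum at most $n^{C_r}$, and each monomial involves at most $C_r$ blocks. The other blocks factor out. Hence
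$$|\mathbf Ee^{\mathrm iU}|\le C_rn^{-r/2}+n^{C_r}\exp\{-cc_1(L/4-C_r)n^{-\varepsilon}\}.$$
Since $L\ge n^{2\varepsilon}$ and $r$ is arbitrary, the first claim follows.

**The top range.** Now let $H$ be connected and $c_0\le|\theta|\le\pi$. Use the same construction with $\Gamma=H$ and $m=1$. Then $U_*=0$, and each block has one transversal set, with $c_S=1$. Thus
$$\mathbf Ee^{\mathrm iU_l}=1-(1-\cos\theta)\prod_{e\in\mathcal A_l}2\pi_e(1-\pi_e)\in[0,1-c],$$
and $\mathbf Ee^{\mathrm iU}\le e^{-cL/4}$. $\square$

## 6. Proofs of the main results

### Proof of Theorem A

Vary only the coefficient of $H$, by $z\in\mathbb C$. Write $\mu(z)=\sum_jn^{2-j}\mu_j(z)$ for the sum in (11), truncated at an order as large as needed. Primes now denote derivatives. Implicit differentiation of $f'(p)=0$ gives $dp/dz=2|H|p^{|H|-1}s/\rho$. Differentiating $\rho/s=-2f''(p)$ as well, we find
$$\mu_0'(0)=2|H|^2p^{2|H|-2}s/\rho>0,\qquad\mu_0''(0)/\mu_0'(0)^{3/2}=\gamma_H.\tag{17}$$
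Let $\varphi(t)=\mathbb Ee^{\mathrm itX_H}$. By (11), for $|t|\le n^{-1/2}$,
$$\varphi'(t)=\mathrm i\mu(\mathrm it)\varphi(t)+O(n^{-M}).\tag{18}$$

**Mean and variance.** At $t=0$, (18) gives $\mathbb EX_H=\mu(0)+O(n^{-M})$. Hence
$$\mathbb E\big[(X_H-\mathbb EX_H)e^{\mathrm itX_H}\big]=(\mu(\mathrm it)-\mu(0))\varphi(t)+O(n^{-M}).$$
Take $t=n^{-M/2}$ and use $|X_H|\le n^2$. This gives
$$\varsigma^2:=\operatorname{Var}X_H=\mu'(0)+O(n^{6-M/2}).$$
Since $M$ is arbitrary, the claims about the mean and variance follow.

**Low frequencies.** Each $\mu_j$ is real on the real axis. So $\operatorname{Re}(\mathrm i\mu(\mathrm it))\le-cn^2t$ for $0\le t\le n^{-1/2}$, and variation of constants in (18) does not amplify the error. Negative $t$ follow by conjugation. Thus, for $|u|\le\varsigma n^{-1/2}$,
$$\mathbb Ee^{\mathrm iuW_H}=e^{\Lambda(u)}+O(n^{-M}),\qquad\Lambda(u)=\int_0^{\mathrm iu/\varsigma}(\mu(z)-\mu(0))\,dz,\qquad\operatorname{Re}\Lambda(u)\le-cu^2 .$$
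For $|u|\le\log n$, Taylor's formula gives
$$\Lambda(u)=-\frac{u^2}2+\sum_{r=3}^{M+2}\frac{\mu^{(r-1)}(0)}{\varsigma^r}\frac{(\mathrm iu)^r}{r!}+O(n^{-M}).$$
Each ratio $\mu^{(r-1)}(0)/\varsigma^r$ is $n^{2-r}$ times an asymptotic series in $1/n$. Exponentiate, collect powers of $1/n$, and replace $(\mathrm iu)^r$ by the $r$th Hermite polynomial. This defines the $Q_j$, and (17) identifies $Q_1$. We obtain
$$\mathbb Ee^{\mathrm iuW_H}-\int e^{\mathrm iux}\phi_M(x)\,dx=O(n^{-M})\tag{19}$$
for $|u|\le\log n$. For $\log n\le|u|\le\varsigma n^{-1/2}$, both terms in (19) are $O(n^{-M})$.

**High frequencies.** We have $\sigma_H=\varsigma n^{v-2}/\operatorname{aut}(H)\asymp n^{v-1}$. Apply Proposition 5 with $\theta=u/\sigma_H$. It extends (19), for every $M$, to $|u|\le\Theta:=cn^{k_H-1}$. If $H$ is connected, it extends (19) to $|u|\le\pi\sigma_H$.

**Part (c).** Apply Fourier inversion on $\mathbb Z$, using (19) with $M+v$ in place of $M$.

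**Part (a).** The difference in (19) is also $O(|u|)$. Esseen's smoothing inequality therefore gives
$$d_K(W_H,\phi_M)=O(\Theta^{-1}+n^{-M}\log n).$$

For $d_W$, let $\psi$ be $1$-Lipschitz with $\psi(0)=0$. Since $|W_H|\le Cn$ and $\phi_M$ has Gaussian tails, we may assume $\psi$ is supported in $[-2Cn,2Cn]$. Then $\|\psi\|_1=O(n^2)$. Take a fixed probability density with finite first moment and Fourier support in $[-1,1]$. Convolving $\psi$ with its rescaling to width $1/\Theta$ changes $\psi$ uniformly by $O(1/\Theta)$. Fourier inversion and (19) then give
$$d_W(W_H,\phi_M)=O(\Theta^{-1}+\Theta n^{2-M}).$$
Take $M$ large and discard the terms of $\phi_M$ with $j\ge k_H-1$.

**Part (b).** If $H$ is not a matching, then $k_H\ge3$. By (a), $W_H$ is within $O(n^{-2})$ of $\phi_2$ in both distances. The primitive of $\phi_2-\phi$ is $\frac{\gamma_H}{6n}(1-x^2)\phi(x)$. Finally, $(1-x^2)\phi(x)$ has supremum norm $\phi(0)$ and $L^1$ norm $4\phi(1)$. $\square$

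### Proof of Theorem B

Formula (1) was proved in Section 4.

**Part (a).** Vary only $\beta_1$. By (11), for $|t|\le n^{-1/2}$,
$$\mathbb E\big[D_He^{\mathrm itX_{K_2}}\big]=\mathbb E\big[e^{\mathrm itX_{K_2}}\big]\sum_{j=0}^{M+1}n^{2-j}\nu_j(\mathrm it)+O(n^{-M}),$$
where the $\nu_j$ are holomorphic and $\nu_j(0)=0$. Moreover,
$$\nu_0(z)=p(z)^{|H|}-p^{|H|}-|H|p^{|H|-1}(p(z)-p)=O(z^2).$$
Substitute $t=u/\sqrt{\operatorname{Var}X_{K_2}}$ and expand as in the proof of (19). Because of these vanishing orders, no positive power of $n$ survives. We get
$$\mathbb E[D_He^{\mathrm iuW}]=e^{-u^2/2}\Pi_n(u)+O(n^{-3}),$$
where $\Pi_n$ is a polynomial of bounded degree with bounded coefficients. Proposition 5, applied to each monomial of $D_H$, extends this to $|u|\le\pi\sigma_{K_2}$.

Put $x_m=(m-\mathbb EN_{K_2})/\sigma_{K_2}$. Fourier inversion gives
$$\big|\mathbb E[D_H1_{\{N_{K_2}=m\}}]\big|\le Cn^{-1}e^{-x_m^2/4}+Cn^{-3}.$$
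Multiply by $1+|x_m|$, which is $O(n)$, and sum over $0\le m\le\binom n2$. The sum is bounded.

**Part (b).** Let $\mathbb P_h$ be the law on $\Omega$ with Hamiltonian $T+\sum_{j\ge2}h_j\widetilde X_{H_j}$. By (3), for small $h$ this is a stable pair with the same $p$. By (1),
$$\mathbb E_h\widetilde X-\mathbb E\widetilde X=n\Sigma h+O(1+n|h|^2).$$
Take $h=\theta/\sqrt n$ for a fixed real vector $\theta$. Then
$$\log\mathbb Ee^{h\cdot D}=\int_0^1h\cdot(\mathbb E_{th}\widetilde X-\mathbb E\widetilde X)\,dt=\tfrac12\theta^{\mathsf T}\Sigma\theta+O(n^{-1/2}).$$
This proves the unconditional limit and the convergence of moments. Next,
$$\mathbb E\big[e^{h\cdot D}\mid N_{K_2}=m\big]=\mathbb E\big[e^{h\cdot D}\big]\,\frac{\mathbb P_h(N_{K_2}=m)}{\mathbb P(N_{K_2}=m)}.$$
Since $p$ is unchanged, (11) shows that the tilt moves the mean of $N_{K_2}$ by $O(\sqrt n)$. It multiplies the variance by $1+o(1)$. By Theorem A(c), the last ratio tends to $1$, uniformly for $|x_m|$ bounded. This proves the conditional limit. Since $W$ is tight, asymptotic independence follows. $\square$

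### Proof of Theorem C

In (3), replace $\beta_j$ by $t\beta_j$ for $j\ge2$, keeping $p$ fixed. These pairs are stable for $0\le t\le1$. At $t=0$ the model is $G(n,p)$. Hence
$$\log\sum_{y\in\Omega}e^{T(y)}=-\binom n2\log(1-p)+\int_0^1\sum_{j\ge2}\beta_j\,\mathbb E_t\widetilde X_{H_j}\,dt+O(e^{-cn^2}).$$
Inserting (11) gives the expansion. Along the path, $\lambda_t=1-2tsa$ and $\tau_t=t\tau$. The values of $F_0$ and $F_1$ follow from (1) and the identities
$$f(p)=-\tfrac12\log(1-p)+\sum_j\beta_j(1-|H_j|)p^{|H_j|},\qquad\int_0^1sa(\lambda_t^{-1}-1)\,dt=-\tfrac12(\log\lambda+1-\lambda).\qquad\square$$

### Proof of Corollary D

The function $f''(u)$ has the sign of $12\beta_2u^2(1-u)-1$, which is strictly unimodal with mode $2/3$. By Rolle's theorem, $f''$ has two zeros in $(p_1,p_2)$. So $p_1<2/3<p_2$, both $f''(p_i)$ are negative, and there is no third maximizer. By Proposition 1, both phases are stable. The two wells carry all but $O(e^{-cn^2})$ of the mass.

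Put $\alpha_i=1-\lambda(p_i)=6\beta_2p_i^2(1-p_i)$, which lies in $(0,\frac12)$. Let $G(\alpha)=-\frac12(\log(1-\alpha)+\alpha)$. Theorem C gives
$$F_1(p_i)=-f(p_i)-2\beta_2p_i^3+G(\alpha_i)+\frac{1-p_i}{12p_i}\alpha_i^2 .$$
Let $\delta=p_2^3-p_1^3$. Since $\delta\ge p_2(p_2^2-p_1^2)\ge\frac23(p_2^2-p_1^2)$, we have $\alpha_2-\alpha_1\le3\beta_2\delta$. Also $0\le G'\le\frac12$ on $[0,\frac12]$, and $\frac{1-p_2}{p_2}\le\min\{\frac12,\frac{1-p_1}{p_1}\}$. Using $f(p_1)=f(p_2)$, we obtain
$$F_1(p_2)-F_1(p_1)\le-2\beta_2\delta+\Big(\frac12+\frac1{24}\Big)(\alpha_2-\alpha_1)_+\le-\frac38\beta_2\delta .$$
By Theorem C, the ratio of the weights of the two wells is $\exp\{n(F_1(p_2)-F_1(p_1))+O(1)\}$. $\square$
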